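\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\px}{\partial_x}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}

\begin{document}

\title[Decay and asymptotics for mKdV with a potential]{Decay and asymptotics for the modified KdV equation with a potential and variable coefficient nonlinearities}
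\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of small, localized solutions to the modified KdV equation with a compactly supported potential of arbitrary size and with variable coefficient quadratic and cubic nonlinearities. These solutions decay at the Airy rate if and only if the linear part has no eigenvalue. Neither symmetry nor a condition at zero energy is required. The inhomogeneity remains visible at leading order: the self-similar profile solves the Painlev\'e~II equation on two half-lines and obeys a Dirichlet condition or a nonlinear transmission condition at the origin. The proof combines a conserved $L^2$-level energy with local smoothing estimates for an adapted scaling vector field.
\end{abstract}

\maketitle

\section{Introduction}

We study the modified Korteweg-de Vries (mKdV) equation in an inhomogeneous medium,
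\begin{equation}\label{eq:mkdv}
\left\{\begin{aligned}
\partial_t u+\px^3u&=\px\bigl(V(x)u+\alpha(x)u^2+\beta(x)u^3\bigr),\\
u|_{t=0}&=u_0 .
\end{aligned}\right.
\end{equation}
All functions are real-valued and smooth, and $V$, $\alpha$ and $\beta'$ are supported in $(-R,R)$ for some $R\geq1$. We write $I=[-R,R]$ and denote by $\beta_\pm$ the value of $\beta$ for $\pm x\geq R$. The coefficients may be large, and $\beta_+,\beta_-$ may be any real numbers. Our aim is to decide when small, localized solutions disperse and to describe them as $t\to\infty$.

\medskip

Equations of the form \eqref{eq:mkdv} model long waves over a variable bottom, with $V$ describing the change of the wave speed. The linear part is
\[
\partial_tu=\px\cH u,\qquad \cH=-\px^2+V(x).
\]
Airy waves of frequency close to zero hardly move. They stay on the inhomogeneity, where they have size $t^{-1/3}$. With respect to the scaling of the mKdV equation, a localized quadratic term is critical and a localized potential is supercritical. Hence neither of them is a short-range perturbation, however small its coefficient.

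\medskip

For constant coefficients the small data theory is well developed. Segur-Ablowitz \cite{SA81} found that a Painlev\'e~II transcendent governs the region $|x|\lesssim t^{1/3}$. Complete asymptotics were derived from integrability by Deift-Zhou \cite{DZ93}, see also Chen-Liu \cite{CL21}. Hayashi-Naumkin \cite{HN99,HN01} proved sharp decay and convergence to a self-similar solution without using integrability. Their results were refined by Harrop-Griffiths \cite{HG16} and Germain-Pusateri-Rousset \cite{GPR16}. Later work treats a critical function space \cite{CCV21}, complex solutions \cite{St21}, and higher order perturbations of the nonlinearity \cite{CLT25}. The approach of \cite{HN99,HN01,HG16,GPR16} relies on the scaling symmetry and on $L^2$ energy estimates, and \eqref{eq:mkdv} has neither that symmetry nor a conserved $L^2$ norm.

For KdV-type equations with variable coefficients, much is known about solitary waves in slowly varying media, see Dejak-Sigal \cite{DS06}, Holmer-Perelman-Zworski \cite{HPZ11} and Mu\~noz \cite{Mu11}. Small dispersive solutions with critical nonlinearities and variable coefficients have been studied for the Schr\"odinger equation \cite{GPR18,CP22,Po26} and for the Klein-Gordon equation \cite{LLS20,LLS21}. In those problems a zero energy resonance is a serious obstacle. For instance, the global result of Chen-Pusateri \cite{CP22} imposes a symmetry on the resonance, and the result of Polneau \cite{Po26} without this assumption is almost global. We are not aware of an earlier result on sharp decay or on asymptotics of small solutions to \eqref{eq:mkdv} with a localized potential or a localized quadratic term.

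\medskip

Our first result characterizes the potentials for which small solutions disperse.

\begin{theorem}\label{thm:main}
The following statements are equivalent.
\begin{enumerate}
\item[(i)] The operator $\px\cH$ on $L^2(\R;\mathbb C)$, with domain $H^3$, has no eigenvalue.
\item[(ii)] There exists $\eps_0>0$ such that for every real Schwartz function $u_0$ with
\[
\eps:=\|u_0\|_{H^2}+\|xu_0\|_{L^2}\leq\eps_0,
\]
the solution to \eqref{eq:mkdv} exists for all $t\geq0$ and satisfies
\begin{equation}\label{eq:decay}
|u(t,x)|\lesssim\eps\,t^{-\frac13}\jap{t^{-\frac13}x}^{-\frac14},\qquad t\geq1,\ x\in\R .
\end{equation}
\end{enumerate}
\end{theorem}

The bound \eqref{eq:decay} is the one obeyed by the fundamental solution of the Airy equation. The main new ingredients are a conserved energy for the linear flow that is equivalent to the $L^2$ norm, and a modification of the scaling vector field that is adapted to a zero energy resonance.

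\begin{remark}\label{rem:examples}
Condition \textup{(i)} holds if $(x-x_0)V'(x)\leq0$ for some $x_0$. This covers $V=0$ and single bumps of any height. It also holds for all small potentials with a zero energy resonance, and it fails whenever $\cH$ has a negative eigenvalue. See Lemma~\ref{lem:positive} and Remark~\ref{rem:verify}.
\end{remark}

The asymptotics depend on the behavior of $\cH$ at zero energy. Let $\varphi$ be the solution to $\cH\varphi=0$ with $\varphi=1$ on $[R,\infty)$. We call $V$ \emph{resonant} if $\varphi$ is bounded and \emph{generic} otherwise. In the resonant case $\varphi$ equals a constant $\rho$ on $(-\infty,-R]$, and (i) implies $\varphi>0$. Consider functions $U$, smooth up to the origin from either side, that solve
\begin{equation}\label{eq:PII}
U''=sU+\beta_\pm U^3\quad\text{for }\pm s>0
\end{equation}
together with the interface conditions
\begin{align}
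&U(0+)=U(0-)=0&&\text{if $V$ is generic},\label{eq:ifgen}\\
&U(0-)=\rho\,U(0+),\quad U'(0+)-\rho\,U'(0-)=U(0+)^2\int_\R\alpha\varphi^3\ud x&&\text{if $V$ is resonant}.\label{eq:ifres}
\end{align}
We set $\|U\|_*=\sup_{s\neq0}\bigl(\jap s^{1/4}|U|+\jap s^{-1/4}|U'|\bigr)$ and $\tau=(3t)^{1/3}$.

\begin{corollary}\label{cor:asymptotics}
Assume \textup{(i)}. There is a constant $\nu>0$ such that the following holds for $t\geq1$ if $\eps$ is small enough.
\begin{enumerate}
\item[(a)] There is exactly one solution $U$ to \eqref{eq:PII} and the interface conditions with $\|U\|_*\leq\nu$ and
\[
\lim_{S\to\infty}\int_{-S}^SU\ud s=M:=\int_\R u_0\ud x .
\]
It satisfies $\|U\|_*\lesssim\eps$ and
\begin{equation}\label{eq:selfsim}
\sup_{|x|\geq R}\bigl|u(t,x)-\tau^{-1}U(x/\tau)\bigr|\lesssim\eps\,t^{-\frac12+C\eps}.
\end{equation}
\item[(b)] If $V$ is generic, then $U=0$ on $(0,\infty)$ and, uniformly on $I$,
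\[
u(t,x)=\tau^{-2}\,\frac{U'(0-)}{\varphi'(-R)}\,\varphi(x)+O\bigl(\eps t^{-\frac56+C\eps}\bigr).
\]
If $V$ is resonant, then $u(t,x)=\tau^{-1}U(0+)\varphi(x)+O(\eps t^{-\frac12+C\eps})$ uniformly on $I$.
\item[(c)] There is a function $W:(0,\infty)\to\mathbb C$ with $|W|\lesssim\eps$ such that for $x\leq-\tau$ and $\xi=\sqrt{|x|/(3t)}$,
\[
\sqrt{3t\xi}\;u(t,x)=\Re\Bigl(W(\xi)\,e^{i(2t\xi^3-\frac\pi4-\frac{\beta_-}4|W(\xi)|^2\log(3t\xi^3))}\Bigr)+O\bigl(\eps t^{-\frac16+C\eps}+\eps(t\xi^3)^{-\frac13}\bigr).
\]
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem:profile}
The proof gives $U=M(\Theta+O(\eps))$ on bounded sets. Here $\Theta=\frac32(\Ai-\frac1{\sqrt3}\Bi)\mathbf 1_{s<0}$ in the generic case, and
\[
\Theta=\frac3{1+\rho+\rho^{-1}}\Bigl(\Ai\,\mathbf 1_{s>0}+\Bigl(\frac{\rho+\rho^{-1}}2\Ai+\frac{\rho-\rho^{-1}}{2\sqrt3}\Bi\Bigr)\mathbf 1_{s<0}\Bigr)
\]
in the resonant case. For $V=0$ we recover $\Theta=\Ai$. An arbitrarily low bump therefore removes the right half of the profile, and it multiplies the amplitude of the oscillatory tail of $\Theta$ by $\sqrt3$. If $V=0$, $\int\alpha\neq0$ and $M\neq0$, then $U$ has a corner at the origin.
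\end{remark}

\subsection{Self-similar coordinates and equations}

Assume (i) and define
\[
(\varphi_0,m)=(0,x)\ \text{ if $V$ is generic},\qquad (\varphi_0,m)=\Bigl(\varphi,\ \frac1\varphi\int_0^x\varphi\Bigr)\ \text{ if $V$ is resonant}.
\]
In both cases $m(x)=x+m_\pm$ for $\pm x\geq R$, with constants $m_\pm$, and $\pm m(\pm R)>0$. We write \eqref{eq:mkdv} as $u_t=E_x$ and introduce the unknown $y$ by
\[
N=\alpha u^2+\beta u^3,\qquad E=\cH u+N,\qquad y=mu+3tE .
\]
For constant coefficients, $y$ is the primitive of $(3t\partial_t+x\px+1)u$ used in \cite{HN99,HG16,GPR16}.

Let $\mathcal L=\cH+2\alpha u+3\beta u^2$. Since $E_t=\mathcal Lu_t$, we have $y_t-\mathcal Ly_x=mE_x+3E-\mathcal L(mu)_x$. Inserting $E_x=\mathcal Lu_x+V'u+\alpha'u^2+\beta'u^3$ and $u_{xx}=Vu+N-E$, we find
\begin{equation}\label{eq:y}
y_t=\cH y_x+(2\alpha u+3\beta u^2)y_x+f,
\end{equation}
where
\begin{equation}\label{eq:f}
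f=3(1-m')E+(mV'+2m'V+m''')u+3m''u_x+(m\alpha)'u^2+m\beta'u^3 .
\end{equation}
The source $f$ is supported in $I$.

For $|x|\geq R$ we use the coordinates and unknowns
\[
\sigma=\log\tau,\qquad s=m(x)/\tau,\qquad v(\sigma,s)=\tau u(t,x),\qquad Y(\sigma,s)=y(t,x).
\]
The variable $s$ ranges over $\cD_\tau=(-\infty,s_-]\cup[s_+,\infty)$, where $s_\pm=m(\pm R)/\tau$. On the two components,
\begin{equation}\label{eq:v}
v_{ss}=sv+\beta_\pm v^3-Y,\qquad v_\sigma=Y_s,\qquad \|Y\|_{L^2(\cD_\tau)}\leq\eta:=\tau^{-\frac12}\|y(t)\|_{L^2}.
\end{equation}

\subsection{Outline of the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:asymptotics}}

By \eqref{eq:v}, the solution converges to a Painlev\'e profile once $\|y\|_{L^2}$ grows at a power rate below $t^{1/6}$. We prove that
\begin{equation}\label{eq:ygrowth}
\|y(t)\|_{L^2}\lesssim\eps\,t^{C\eps}.
\end{equation}
The usual energy estimate for \eqref{eq:y} produces the term $\int V'y^2$, which has no decay. We use instead the quadratic form
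\[
(By,y)=\frac{3\sqrt3}{\pi}\int_0^\infty\bigl(\px(\cH\px-r^3)^{-1}y,\,y\bigr)\,r\ud r .
\]
It is conserved by $y_t=\cH y_x$ and is equivalent to $\|y\|_{L^2}^2$. Moreover, $B-1$ gains one derivative and one power of $\jap x^{-1}$, so the term $3\beta u^2y_x$ can still be integrated by parts. Building conserved energies by integration in a spectral parameter is an idea from the integrable theory \cite{KVZ18,KT18}.

It remains to treat the localized terms $2\alpha uy_x$ and $f$, whose coefficients are not integrable in time. We pair them with local bounds for $By$. This use of local decay against the commutator of a vector field with a localized coefficient is due to Lindblad-L\"uhrmann-Soffer \cite{LLS20} in the Klein-Gordon setting. Here it takes the form of smoothing estimates in the spirit of Kato \cite{Ka83} and Kenig-Ponce-Vega \cite{KPV93}. On a dyadic time interval, $By$ is large on $I$ only in the direction of $\varphi_0$. The weight $m$ is chosen so that $f$ is almost orthogonal to that direction.

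For the pointwise bounds we follow the strategy of Harrop-Griffiths \cite{HG16}. It consists of an $H^{-1}$ bound in the self-similar region and of the testing by wave packets of Ifrim-Tataru \cite{IT15} in the oscillatory region. We build the packets from exact Airy functions. The interface conditions come from solving an ODE across $I$.

\medskip

\noindent{\it Organization of the paper:} Section~\ref{sec:prelim} contains the linear theory. The bound for $y$ is proved in Section~\ref{sec:energy}, Theorem~\ref{thm:main} in Section~\ref{sec:decay}, and Corollary~\ref{cor:asymptotics} in Section~\ref{sec:asymptotics}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and local theory}

Implicit constants may depend on $V,\alpha,\beta$ and $R$. We write $\jap x=(1+x^2)^{1/2}$ and $(f,g)=\int fg\ud x$, and transposes refer to this bilinear pairing. We fix an even cut-off $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and set $\chi_\ell(x)=\chi(x/\ell)$. Condition (i) is assumed throughout, except in Remark~\ref{rem:verify} and in the proof that (ii) implies (i).

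The coefficients of \eqref{eq:mkdv} are smooth with bounded derivatives, so the classical energy method \cite{Ka83} applies. It yields a unique maximal solution $u\in C^\infty([0,T_*);\cS)$, which can be continued as long as its $H^2$ norm stays bounded. Integrating by parts, and noting that $4\int\beta u_x^3u_{xx}=-\int\beta'u_x^4$, one obtains
\begin{equation}\label{eq:H2}
\frac{\mathrm d}{\mathrm dt}\|u\|_{H^2}^2\leq C(Z)\|u\|_{H^2}^2,\qquad Z=\|u\|_{L^\infty}+\|uu_x\|_{L^\infty}+\|u_x\|_{L^\infty(I)},
\end{equation}
with $C(\cdot)$ nondecreasing. Thus $T_*=\infty$ if $Z$ stays bounded. Given $t_0$, it also follows that $T_*>t_0$ and $\|u\|_{H^2}\lesssim_{t_0}\eps$ on $[0,t_0]$ if $\eps$ is small depending on $t_0$. Since $y(0)=mu_0$ and $\|f\|_{L^2}+\|E\|_{L^2}\lesssim\|u\|_{H^2}$, the $L^2$ estimate for \eqref{eq:y} then gives
\begin{equation}\label{eq:local}
\sup_{0\leq t\leq t_0}\bigl(\|u\|_{H^2}+\|y\|_{L^2}+\|xu\|_{L^2}\bigr)\lesssim_{t_0}\eps .
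\end{equation}

\subsection{Airy functions}

We use the standard facts in \cite[Chapter~9]{DLMF}. For $s\leq0$ let $\cA=\sqrt\pi(\Ai-i\Bi)$. Then $|\cA|\lesssim\jap s^{-1/4}$, $|\cA'|\lesssim\jap s^{1/4}$, $\Im(\bar\cA\cA')=-1$, and
\begin{equation}\label{eq:Airy}
\cA(s)=|s|^{-\frac14}e^{i\theta(s)}\bigl(1+O(|s|^{-\frac32})\bigr),\qquad\theta(s)=\tfrac23|s|^{\frac32}-\tfrac\pi4,\qquad s\leq-1 .
\end{equation}
For real $w$ we put $\gamma[w]=i(\bar\cA w'-\bar\cA'w)$. Then
\begin{equation}\label{eq:gamma}
w=\Re(\gamma[w]\cA),\qquad w'=\Re(\gamma[w]\cA'),\qquad\gamma[w]'=i\bar\cA\,(w''-sw).
\end{equation}
In particular, $|\gamma[w]|\simeq\jap s^{1/4}|w|+\jap s^{-1/4}|w'|$.

\begin{lemma}\label{lem:ode}
Let $\cD=[s_1,\infty)$ with $0\leq s_1\leq1$, or $\cD=(-\infty,s_1]$ with $-1\leq s_1\leq0$. Let $w$ be a real solution to $w''=(s+q)w+F$ on $\cD$, where $\sup\jap s^{1/2}|q|$ is sufficiently small.
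\begin{enumerate}
\item[(a)] We have $\|w\|_{C^1(\cD\cap[-16,16])}\lesssim\|w\|_{H^{-1}(\cD\cap\{1<|s|<2\})}+\|F\|_{L^2}$.
\item[(b)] If $\cD=[s_1,\infty)$ and $w=O(\jap s^{-1/4})$, then $\jap s^{3/4}|w|+\jap s^{1/4}|w'|\lesssim|w(s_1)|+\|F\|_{L^2}$.
\item[(c)] If $\cD=(-\infty,s_1]$, then $|\gamma[w](s)|\lesssim\jap s^{1/8}|\gamma[w](s_1)|+\jap s^{1/4}\|F\|_{L^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\cD\cap\{1<|s|<2\}$ we have $\|w''\|_{L^2}\lesssim\|w\|_{L^2}+\|F\|_{L^2}$. Interpolation between $H^2$ and $H^{-1}$ gives (a) on this interval, and Gronwall's inequality extends it.

The Dirichlet Green's function of $-\partial_s^2+s$ on $[s_1,\infty)$ is bounded by $C\jap s^{-1/4}\jap{s'}^{-1/4}\exp(-\frac23|s^{3/2}-s'^{3/2}|)$, and an $s$-derivative costs a factor $\jap s^{1/2}$. Its $L^2_{s'}$ norm is therefore $O(\jap s^{-3/4})$, which proves (b) for $q=0$. In general $qw\in L^2$. We move this term into $F$ and absorb it.

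Part (c) follows from Gronwall's inequality, since $|\gamma[w]'|\leq\frac18\jap s^{-1}|\gamma[w]|+C\jap s^{-1/4}|F|$.
\end{proof}

\subsection{Resolvent bounds}

Let $\Sigma=\{r\neq0:|\arg r|\leq\pi/6\}$, so that $\lambda=r^3$ ranges over $\{\Re\lambda\geq0\}\setminus\{0\}$. The operator $-\px^3-r^3$ has the fundamental solution
\[
e_r(x)=-\frac{e^{-rx}}{3r^2}\quad(x\geq0),\qquad e_r(x)=\sum_{\mu=re^{\pm i\pi/3}}\frac{e^{\mu x}}{3\mu^2}\quad(x\leq0).
\]
For $j=0,1,2$ we have $|e_r^{(j)}|\lesssim|r|^{j-2}$ on $\Sigma$, with an additional factor $e^{-r|x|/2}$ if $r>0$. We set $G^0_rg=e_r'*g$.

We will need a flux identity. Suppose that $\lambda=r^3=ik^3$ with $k\in\R\setminus\{0\}$, that $g\in C_c^\infty$, and that $w=p'$ with $p=e_r*(g-Vw)$. Then $\cH w=\lambda p+g$, and hence
\[
\bigl(|\lambda p|^2+2\Re(\lambda w\bar w')\bigr)'=-2\Re(\lambda w\bar g).
\]
The function $p$ decays exponentially at $+\infty$. At $-\infty$ we have $w=be^{ikx}$ for some $b\in\mathbb C$, up to an exponentially small term. Integration gives
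\begin{equation}\label{eq:flux}
3k^4|b|^2=2\Re\bigl(\lambda\,(w,\bar g)\bigr).
\end{equation}

\begin{lemma}\label{lem:resolvent}
For $r\in\Sigma$ the operator $1+G^0_rV$ is invertible on $L^2(I)$. Let $w=(1+G_r^0V)^{-1}F$ and define $z=-G_r^0Vw$ on $\R$. There exists $r_0\in(0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] If $|r|\geq r_0$, then $\|w\|_{L^2(I)}\lesssim\|F\|_{L^2(I)}$.
\item[(b)] Let $|r|\leq r_0$, let $F$ be Lipschitz, and put $\cN=\|F\|_{L^\infty(I)}+|r|^{-1}\|F'\|_{L^\infty(I)}$. Then
\[
w=w(R)\varphi_0+O(|r|\cN)\ \text{ on }I,\qquad|w(R)|\lesssim\cN,
\]
and on $\R$ we have $|z|\lesssim\cN$ and $|z'|\lesssim(|r|+\mathbf 1_I)\cN$. For $r>0$ the last two bounds hold with an additional factor $e^{-r|x|/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $G_r^0V$ is compact on $L^2(I)$, depends continuously on $r\in\Sigma$, and has norm $O(|r|^{-1})$. A solution to $w=-G_r^0Vw$ extends by this formula to a solution of $\px\cH w=r^3w$ on $\R$. It decays exponentially at both ends. This is clear if $|\arg r|<\pi/6$, and it follows from \eqref{eq:flux} with $g=0$ otherwise. By (i), $w=0$. This proves the invertibility, and (a) for any choice of $r_0$.

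For (b), write $z=P'$ with $P=-e_r*(Vw)$, and let $\|\cdot\|$ be the norm of $L^\infty(I)$. We have $P'''+r^3P=Vw$. Moreover, $P'=-rP$ on $[R,\infty)$ and $P''-rP'+r^2P=0$ on $(-\infty,-R]$. Hence $P=-z(R)/r+O(\|z\|)$ on $I$, and
\begin{gather}
w'=z'+F',\qquad z''=Vw+O(|r|^2\|z\|)\quad\text{on }I,\label{eq:bvp1}\\
z'(R)=-rz(R),\qquad z'(-R)=r\bigl(z(R)+z(-R)\bigr)+O(|r|^2\|z\|).\label{eq:bvp2}
\end{gather}
Put $c=w(R)$. We solve the system \eqref{eq:bvp1} for $(w,z')$ from $x=R$ and use $\|z\|\leq\|w\|+\cN$. For small $r_0$ this gives $\|z\|\lesssim|c|+\cN$ and
\begin{equation}\label{eq:bvp3}
|w-c\varphi|+|z'-c\varphi'|\lesssim|r|(|c|+\cN)\quad\text{on }I.
\end{equation}

If $V$ is generic, then $\varphi'(-R)\neq0$. Comparing \eqref{eq:bvp2} with \eqref{eq:bvp3} at $x=-R$, we obtain $|c|\lesssim|r|\cN$.

If $V$ is resonant, we integrate $(\varphi z'-\varphi'w)'=-\varphi'F'+O(|r|^2\|z\|)$ over $I$ and obtain
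\[
z'(R)-\rho z'(-R)=O(|r|\cN+|r|^2|c|).
\]
We insert \eqref{eq:bvp2}, together with $z(R)=c+O(\cN)$ and $z(-R)=\rho c+O(\cN+|r||c|)$. The result is
\[
(1+\rho+\rho^2)\,c=O(\cN+|r||c|).
\]
Since $1+\rho+\rho^2\geq\frac34$, we conclude that $|c|\lesssim\cN$.

The bounds on $I$ now follow from \eqref{eq:bvp3}. Outside $I$, the function $z$ is a combination of the exponentials in $e_r$, with Cauchy data $z(\pm R)=O(\cN)$ and $z'(\pm R)=O(|r|\cN)$. This gives the remaining bounds.
\end{proof}

We define
\[
K_r=-G_r^0V(1+G_r^0V)^{-1}G_r^0,\qquad G_r=G^0_r+K_r .
\]
If $F=G_r^0g$ in Lemma~\ref{lem:resolvent}, then $K_rg=z$, and $G_rg=w$ on $I$. For $|\arg r|<\pi/6$ we have
\[
G_r=\px(\cH\px-r^3)^{-1}.
\]
The reflection $x\mapsto-x$ conjugates the transpose $G_r^t$ to the operator $G_r$ for the potential $V(-x)$. That potential also satisfies (i), and its resonance, if there is one, is a multiple of $\varphi(-x)$. Thus every bound for $G_r$ below holds for $G_r^t$ as well. Taking $F=e_r'(\cdot-x')$, for which $\cN\lesssim|r|^{-1}$, and transposing, we obtain the following kernel bounds for $r\in\Sigma$ and $x\in\R$:
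\begin{equation}\label{eq:kernel}
\begin{gathered}
|G_r(x,x')|\lesssim|r|^{-1},\qquad|\partial_{x'}G_r(x,x')|\lesssim1\quad\text{for }|x'|>R,\\
G_r(x,\cdot)=c_r(x)\varphi_0+O(1)\quad\text{on }I,\qquad|c_r(x)|\lesssim|r|^{-1}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:positive}
We have $\cH\geq0$. Moreover,
\begin{equation}\label{eq:exterior}
(\cH w,w)\geq\int_{|x|>R}(w')^2\ud x\quad\text{for real }w\in H^2,
\end{equation}
and $\varphi>0$ in the resonant case.
\end{lemma}

\begin{proof}
Let $g\in C_c^\infty$ be real and set $\Phi(\lambda)=\lambda(G_rg,g)$. This function is analytic for $\Re\lambda>0$ and continuous up to the imaginary axis, and $|\Phi(\lambda)|\lesssim_g|\lambda|^{2/3}$ by \eqref{eq:kernel}. By \eqref{eq:flux}, $\Re\Phi\geq0$ on the axis. The Phragm\'en-Lindel\"of principle gives $\Re\Phi\geq0$ in the half-plane.

The operator $\cH\px+\frac12V'$ is skew-adjoint on $H^3$, so $\|(\cH\px-\lambda)^{-1}\|\lesssim\lambda^{-1}$ for large real $\lambda$. Expanding the resolvent, we find $\Phi(\lambda)=\lambda^{-1}(\cH g',g')+O(\lambda^{-2})$ as $\lambda\to+\infty$. Hence $(\cH g',g')\geq0$. The functions $g'$ are dense in $H^1$, so $\cH\geq0$.

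Now extend a function $w\in H^1(I)$ to $\R$ by letting it decrease linearly to zero over longer and longer intervals. In the limit we get $\int_I\bigl((w')^2+Vw^2\bigr)\geq0$, which implies \eqref{eq:exterior}. In the resonant case $\varphi|_I$ is a null vector of this nonnegative Neumann problem. It is therefore the ground state and has no zero.
\end{proof}

\begin{remark}\label{rem:verify}
We verify the examples in Remark~\ref{rem:examples}. Let $\px\cH w=\lambda w$ with $0\neq w\in H^3$. The equation has constant coefficients outside $I$, so $\lambda\neq0$ and $w\in\cS$. The function $p=\cH w/\lambda$ satisfies $p'=w$.

If $(x-x_0)V'\leq0$, then $V\geq0$, and $(\Re\lambda)(\cH w,\bar w)=\Re(\px\cH w,\cH\bar w)=0$ shows that $\lambda$ is imaginary. Pairing $\cH w=\lambda p$ with $((x-x_0)\bar w)'$ and taking real parts gives
\[
\int\Bigl(3|w'|^2+\bigl(V-(x-x_0)V'\bigr)|w|^2\Bigr)\ud x=0,
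\]
which is impossible.

Next let $V$ be resonant and $\|V\|_{L^\infty}$ small. After a reflection we may assume that $\lambda=r^3$ with $r\in\Sigma$, and then $w=-G^0_rVw$. For $|r|\leq r_0$ this is excluded by the proof of Lemma~\ref{lem:resolvent}\textup{(b)}, which does not use \textup{(i)} and is uniform over such $V$. For $|r|\geq r_0$ it is excluded because $\|G_r^0V\|<1$.
\end{remark}

\subsection{A conserved energy}

In this subsection all functions are real and $r>0$. Let
\[
Q_r(y)=(G_ry,y),\qquad p=(\cH\px-r^3)^{-1}y .
\]
Since $y=\cH p'-r^3p$ and $G_ry=p'$, we have $Q_r(y)=(\cH p',p')\geq0$. Put $c_0=3\sqrt3/\pi$.

\begin{proposition}\label{prop:B}
There is a bounded symmetric operator $B$ on $L^2$ with
\begin{equation}\label{eq:B}
(By,y)=c_0\int_0^\infty Q_r(y)\,r\ud r\simeq\|y\|_{L^2}^2 .
\end{equation}
For $y\in H^3$ and $a\in W^{1,\infty}$ it satisfies $(By,\cH y')=0$ and
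\begin{equation}\label{eq:commutator}
|(By,ay')|\lesssim\bigl(\|a'\|_{L^\infty}+\|\jap x^{-1}a\|_{L^\infty}\bigr)\|y\|_{L^2}^2 .
\end{equation}
\end{proposition}

\begin{proof}
{\it Upper bounds.} The symbol of $G_r^0$ has real part $k^4/(k^6+r^6)$, and $c_0\int_0^\infty k^4(k^6+r^6)^{-1}r\ud r=1$. Hence $B=1+K$ with
\[
K=\frac{c_0}2\int_0^\infty(K_r+K_r^t)\,r\ud r .
\]
We claim that $K$ and $\jap x\px K$ are bounded on $L^2$. For $r\geq r_0$, Lemma~\ref{lem:resolvent}(a) and Young's inequality give
\[
\|K_ry\|_{L^2}+\|\jap x\px K_ry\|_{L^2}\lesssim r^{-1}\|G_r^0y\|_{L^2}\lesssim r^{-3}\|y\|_{L^2},
\]
which is integrable against $r\ud r$. For $r\leq r_0$ and $F=G_r^0y$ we have $\cN\lesssim r^{-1}\int e^{-r|x'|/2}|y(x')|\ud x'$. By Lemma~\ref{lem:resolvent}(b),
\[
\int_0^{r_0}\bigl(|K_ry(x)|+\jap x|\px K_ry(x)|\bigr)\,r\ud r\lesssim\int_\R\frac{|y(x')|}{1+|x|+|x'|}\ud x' .
\]
Hilbert's inequality proves the claim. Now \eqref{eq:commutator} follows from
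\[
(By,ay')=-\tfrac12(a'y,y)-\bigl((aKy)',y\bigr).
\]

{\it Conservation.} If $y$ is replaced by $\cH y'$, then $p$ is replaced by $\cH p'$. The polarization of $Q_r$ at the pair $y,\cH y'$ is therefore $(\cH p',(\cH p')')=0$.

{\it Lower bound outside $I$.} Let $y_+=y\mathbf 1_{x>R}$ and $h_r=30r^3\px(r+\px)^{-6}y_+$. The kernel of $(r+\px)^{-1}$ is $e^{-rx}\mathbf 1_{x>0}$, so $h_r$ is supported in $[R,\infty)$. A rotation of the contour shows that
\[
30\int_0^\infty\frac{(ik)^3r^3}{(r+ik)^6}\frac{\mathrm dr}r=1\qquad(k\neq0).
\]
Thus $y_+=\int_0^\infty h_r''\,\frac{\mathrm dr}r$. On $[R,\infty)$ we have $y=-p'''-r^3p$. By \eqref{eq:exterior},
\[
|(y,h_r'')|=|(p'',h_r'''-r^3h_r)|\leq Q_r(y)^{\frac12}\|h_r'''-r^3h_r\|_{L^2}.
\]
Plancherel's theorem and scaling give $\int_0^\infty\|h_r'''-r^3h_r\|^2_{L^2}\,r^{-3}\ud r\lesssim\|y_+\|_{L^2}^2$. By Cauchy-Schwarz, $\|y_+\|_{L^2}^2\lesssim(By,y)^{1/2}\|y_+\|_{L^2}$. Using $(r-\px)^{-1}$ in place of $(r+\px)^{-1}$ gives the same bound on the left. Hence
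\begin{equation}\label{eq:lowerext}
\|y\|_{L^2(\R\setminus I)}^2\lesssim(By,y).
\end{equation}

{\it Lower bound.} If $(By,y)=0$, then $Q_r(y)=0$ for some $r$. This forces $\cH p'=0$ with $p'\in L^2$, so $p=0$ and $y=0$. Suppose now that $\|y_n\|_{L^2}=1$ and $(By_n,y_n)\to0$. Since $B\geq0$, we have $By_n\to0$, and $y_n\rightharpoonup0$ because $B$ is injective. The operator $\mathbf 1_IK$ is compact, so $\mathbf 1_Iy_n=\mathbf 1_I(B-K)y_n\to0$. Together with \eqref{eq:lowerext} this is a contradiction.
\end{proof}

In particular, the group $e^{t\cH\px}$ is uniformly bounded on $L^2$, and hence on the domain $H^3$ of its generator.

\subsection{Local smoothing estimates}

In the next two lemmas $\ell\geq4R$, and all time norms are taken over an interval $J$ with $|J|\leq\ell^3$.

\begin{lemma}\label{lem:smoothing}
Let $z$ solve $z_t-\cH z_x=f_0+\px f_1+f_2$ and vanish at the left endpoint of $J$. Assume that the $f_j$ are smooth and compactly supported in $x$, that $f_1=0$ on $I$, and that $f_2=0$ outside $I$. Then
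\[
\|z_x\|_{L^\infty_xL^2_t}\lesssim\ell\|f_0\|_{L^1_xL^2_t}+\|f_1\|_{L^1_xL^2_t}+\ell\|(f_2,\varphi_0)\|_{L^2_t}+\|f_2\|_{L^2_tL^2_x}.
\]
\end{lemma}

\begin{proof}
Translate $J$ so that it starts at $0$, extend the sources by zero, and continue $z$ for all positive times. It stays bounded in $H^3$. Its Laplace transform satisfies $\px\hat z=-G_r(\hat f_0+\px\hat f_1+\hat f_2)$. On the line $\Re r^3=\ell^{-3}$ we have $|r|\geq\ell^{-1}$, so \eqref{eq:kernel} gives
\[
|\px\hat z(x)|\lesssim\ell\|\hat f_0\|_{L^1}+\|\hat f_1\|_{L^1}+\ell|(\hat f_2,\varphi_0)|+\|\hat f_2\|_{L^2}.
\]
The claim follows from Plancherel's theorem on this line and Minkowski's inequality, because $e^{-t/\ell^3}\simeq1$ on $J$.
\end{proof}

\begin{lemma}\label{lem:Blocal}
Let $y\in C(J;\cS)$ and
\begin{equation}\label{eq:X}
X=\|y\|_{L^\infty_tL^2_x}+\|\px(\chi_\ell y)\|_{L^\infty_xL^2_t}.
\end{equation}
Then $By=c(t)\varphi_0+b$ on $I$, with $\|c\|_{L^2_t}\lesssim\ell X$ and $\|b\|_{L^2_tL^2(I)}\lesssim X\log\ell$.
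\end{lemma}

\begin{proof}
We have $By=\frac{c_0}2\int_0^\infty(G_r+G_r^t)y\,r\ud r$, and by reflection it suffices to treat $G_r$. Let $F=G_r^0y$. Let $n_r(t)$ be the quantity $\cN$ from Lemma~\ref{lem:resolvent} if $r\leq r_0$, and $\|F\|_{L^2(I)}$ otherwise. We claim that
\begin{equation}\label{eq:nr}
\|n_r\|_{L^2_t}\lesssim X\min\bigl(r^{-3},\ \ell^{\frac32}r^{-\frac32}\bigr).
\end{equation}
The second bound holds since $n_r\lesssim r^{-3/2}\|y\|_{L^2}$ by Cauchy-Schwarz. For the first one, write
\[
F=e_r*\px(\chi_\ell y)+e_r'*\bigl((1-\chi_\ell)y\bigr).
\]
By Minkowski's inequality the first term contributes $O(r^{-3}X)$. In the second term the two variables are at distance at least $\ell/2$, so it contributes $O(\ell^{3/2}r^{-3/2}e^{-r\ell/4}X)=O(r^{-3}X)$. This proves \eqref{eq:nr}.

Lemma~\ref{lem:resolvent} now gives the decomposition, with
\[
\|c\|_{L^2_t}\lesssim\int_0^{r_0}\|n_r\|_{L^2_t}\,r\ud r\lesssim\ell X,\qquad
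\|b\|_{L^2_tL^2(I)}\lesssim\int_0^\infty\min(r,1)\|n_r\|_{L^2_t}\,r\ud r\lesssim X\log\ell .\qedhere
\]
\end{proof}

\section{Energy Estimate}\label{sec:energy}

The bootstrap argument is carried out for the quantity
\[
\cK(t)=\sup_{s\in\cD_\tau}\bigl(\jap s^{\frac14}|v|+\jap s^{-\frac14}|v_s|\bigr)+\tau^2\|u-u(t,R)\varphi_0\|_{C^1(I)}+\eta .
\]
From now on $t_0$ is large and $\eps_1$ is small. In particular $\tau\geq4R+|m_+|+|m_-|$ for $t\geq t_0/2$, so that $|s_\pm|\leq1$. Implicit constants do not depend on $t_0$ or $\eps_1$ unless indicated. The bound $\cK(t)\leq\eps_1$ implies
\begin{equation}\label{eq:pointwise}
|u|\lesssim\eps_1\tau^{-1}\jap{x/\tau}^{-\frac14}\ \text{ on }\R,\qquad|uu_x|\lesssim\eps_1^2\tau^{-3}\ \text{ on }\R\setminus I,\qquad|u_x|\lesssim\eps_1\tau^{-1}\ \text{ on }I .
\end{equation}

\begin{proposition}[Energy Estimate]\label{prop:energy}
Suppose that $\cK\leq\eps_1$ on $[t_0/2,T]$. Then for $t_0\leq t\leq T$,
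\[
\|y(t)\|_{L^2}\lesssim(t/t_0)^{C\eps_1}\Bigl(\sup_{[t_0/2,t_0]}\|y\|_{L^2}+\eps_1\Bigr).
\]
\end{proposition}

The choice of $m$ enters the proof through the following cancellation.

\begin{lemma}\label{lem:source}
If $\cK(t)\leq\eps_1$, then $\|f\|_{L^2}\lesssim\eps_1\tau^{-2}$ and $|(f,\varphi_0)|\lesssim\eps_1\tau^{-3}$.
\end{lemma}

\begin{proof}
In the generic case $m=x$ and $|u|\leq\eps_1\tau^{-2}$ on $I$, so the claim is immediate from \eqref{eq:f}.

In the resonant case $(m\varphi)'=\varphi$. Differentiating this identity twice and using $\varphi''=V\varphi$, we find
\[
(mV'+2m'V+m''')\varphi+3m''\varphi'=0 .
\]
In terms of the Wronskian $\Omega=\varphi u_x-\varphi'u$, the source therefore reads
\[
f=3(1-m')E+3m''\Omega/\varphi+(m\alpha)'u^2+m\beta'u^3 .
\]
On $I$ we have $|\Omega|\lesssim\eps_1\tau^{-2}$. Since $E=\tau^{-3}(y-mu)$, we also have $\|E\|_{L^2(I)}\lesssim\eps_1\tau^{-5/2}$. This proves the first bound.

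For the second one we use $\Omega_x=\varphi(N-E)$, $\int m''\Omega=\int(1-m')\Omega_x$ and $(1-m')\varphi=m\varphi'$. The terms containing $E$ cancel, and one more integration by parts gives
\[
(f,\varphi)=-2\int m\alpha\,u\,\Omega\ud x+\int m\,(3\beta\varphi'+\beta'\varphi)\,u^3\ud x=O(\eps_1^2\tau^{-3}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Let $T_j=2^jt_0\leq t'\leq\min(2T_j,T)$ and set
\[
\ell=(3T_j)^{\frac13},\qquad J=[T_j/2,t'],\qquad J'=[T_j,t'],\qquad\Lambda=\sup_J\|y\|_{L^2},\qquad a=3\beta u^2 .
\]
Then $|J|\leq\ell^3$ and $\tau\simeq\ell$ on $J$. Let $X$ be the norm \eqref{eq:X} on $J'$.

\medskip
\noindent{\it Step 1: Smoothing away from $I$.} Let $\omega$ be smooth and nondecreasing, with $\omega'$ compactly supported, $\omega=0$ on $[-\frac12,\frac12]$, and $\omega'\geq1$ for $1\leq|x|\leq2$. Put $\omega_\ell=\omega(\cdot/\ell)$. On the support of $\omega_\ell$ we have $y_t+y_{xxx}=ay_x$. By \eqref{eq:pointwise},
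\[
\frac{\mathrm d}{\mathrm dt}\int\omega_\ell y^2+3\int\omega_\ell'y_x^2=\int\bigl(\omega_\ell'''-\px(\omega_\ell a)\bigr)y^2\lesssim\ell^{-3}\Lambda^2 .
\]
It follows that
\begin{equation}\label{eq:annulus}
\int_J\int_{\ell\leq|x|\leq2\ell}y_x^2\ud x\ud t\lesssim\ell\Lambda^2 .
\end{equation}

\medskip
\noindent{\it Step 2: Smoothing near $I$.} Let $\vartheta(t)$ be a smooth cut-off that vanishes near $T_j/2$, equals $1$ on $J'$, and satisfies $|\vartheta'|\lesssim\ell^{-3}$. The function $z=\vartheta\chi_\ell y$ solves the equation in Lemma~\ref{lem:smoothing} with
\[
f_0=(2\alpha u+a)z_x+(\vartheta'\chi_\ell+\vartheta\chi_\ell'''-\vartheta a\chi_\ell')y,\qquad f_1=3\vartheta\chi_\ell'y_x,\qquad f_2=\vartheta f .
\]
By \eqref{eq:pointwise}, the norm of $2\alpha u+a$ in $L^1_x([-2\ell,2\ell];L^\infty_t)$ is $O(\eps_1\ell^{-1})$. The coefficient of $y$ in $f_0$ is $O(\ell^{-3})$ and is supported in $[-2\ell,2\ell]$. Together with \eqref{eq:annulus} and Lemma~\ref{lem:source}, this gives
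\begin{gather*}
\ell\|f_0\|_{L^1_xL^2_t}\lesssim\eps_1\|z_x\|_{L^\infty_xL^2_t}+\Lambda,\qquad\|f_1\|_{L^1_xL^2_t}\lesssim\Lambda,\\
\ell\|(f_2,\varphi_0)\|_{L^2_t}+\|f_2\|_{L^2_tL^2_x}\lesssim\eps_1\ell^{-\frac12}.
\end{gather*}
We apply Lemma~\ref{lem:smoothing} and absorb the term with $z_x$ to obtain
\begin{equation}\label{eq:Xbound}
X\lesssim\Lambda+\eps_1\ell^{-\frac12}.
\end{equation}

\medskip
\noindent{\it Step 3: Growth of the energy.} Let $\cE=(By,y)$, and split $a=a_1+a_2$ with $a_1=\chi_{\ell/2}\,a$. By Proposition~\ref{prop:B},
\[
\tfrac12\cE'=(By,a_2y_x)+(By,a_1y_x)+(By,2\alpha uy_x)+(By,f).
\]
We integrate the absolute value of each term over $J'$.

Since $|\px a_2|+\jap x^{-1}|a_2|\lesssim\eps_1^2\ell^{-3}$, the first term contributes $O(\eps_1^2X^2)$ by \eqref{eq:commutator}. For the second term we use
\[
\|a_1y_x\|_{L^1_tL^2_x}\lesssim\eps_1^2\ell^{-2}\cdot\ell^{\frac32}\cdot\ell^{\frac12}X,
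\]
so it also contributes $O(\eps_1^2X^2)$. By Lemma~\ref{lem:Blocal}, the third term contributes $O(\ell X\cdot\eps_1\ell^{-1}X)=O(\eps_1X^2)$. Finally, Lemmas~\ref{lem:Blocal} and~\ref{lem:source} give
\[
\int_{J'}|(By,f)|\ud t\lesssim\ell X\cdot\eps_1\ell^{-\frac32}+X\log\ell\cdot\eps_1\ell^{-\frac12}.
\]
In view of \eqref{eq:Xbound}, we arrive at
\[
|\cE(t')-\cE(T_j)|\lesssim(\eps_1+\ell^{-\frac14})\Lambda^2+\eps_1^2\ell^{-\frac12}.
\]

Let $\cE_j$ be the supremum of $\cE$ over $[t_0/2,\min(T_j,T)]$, and let $\ell_j=(3T_j)^{1/3}$. By \eqref{eq:B} we have shown that
\[
\cE_{j+1}\leq\cE_j+C(\eps_1+\ell_j^{-\frac14})\cE_{j+1}+C\eps_1^2\ell_j^{-\frac12}.
\]
The sequence $\ell_j$ grows geometrically and $\ell_0$ is large. Iteration yields $\cE_j\lesssim2^{C\eps_1j}(\cE_0+\eps_1^2)$.
\end{proof}

\section{Decay Estimate}\label{sec:decay}

We next recover the bootstrap quantity from the bound on $y$.

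\begin{proposition}[Pointwise Estimate]\label{prop:pointwise}
Suppose that $\cK\leq\eps_1$ on $[t_0,T]$. Then on this interval
\[
\cK(t)\lesssim\mu:=\cK(t_0)+\sup_{[t_0,T]}\eta+\int_{t_0}^T\eta\,\frac{\mathrm dt}t+\eps_1^3 .
\]
\end{proposition}

\begin{proof}
{\it Step 1: The self-similar region and the right half-line.} Integrating $v_\sigma=Y_s$ in $\sigma$ gives $\|v\|_{H^{-1}(\{1<|s|<2\})}\lesssim\mu$. We apply Lemma~\ref{lem:ode}(a) and (b) with $q=\beta_\pm v^2$ and $F=-Y$. This gives
\begin{equation}\label{eq:step1}
\jap s^{\frac34}|v|+\jap s^{\frac14}|v_s|\lesssim\mu\quad\text{on }\cD_\tau\cap[-16,\infty).
\end{equation}
In particular, $|u(t,\pm R)|\lesssim\mu\tau^{-1}$ and $|u_x(t,\pm R)|\lesssim\mu\tau^{-2}$.

\medskip
\noindent{\it Step 2: The interval $I$.} Here $\cH u=\tau^{-3}y-(\tau^{-3}m+\alpha u+\beta u^2)u$, and the coefficient of $u$ on the right is $O(\tau^{-3}+\eps_1\tau^{-1})$. Solving this ODE from $x=R$, we obtain
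\begin{equation}\label{eq:inside}
\|u-u(t,R)\varphi\|_{C^1(I)}\lesssim|u_x(t,R)|+\tau^{-\frac52}\eta+(\tau^{-3}+\eps_1\tau^{-1})|u(t,R)|\lesssim\mu\tau^{-2}.
\end{equation}
This is the required bound in the resonant case. In the generic case we evaluate the derivative at $x=-R$. Since $\varphi'(-R)\neq0$, we get $|u(t,R)|\lesssim\mu\tau^{-2}$, and hence $\|u\|_{C^1(I)}\lesssim\mu\tau^{-2}$.

\medskip
\noindent{\it Step 3: The oscillatory region.} Let $\gamma=\gamma[v]$, so that $|\gamma|\lesssim\eps_1$. By \eqref{eq:v} and \eqref{eq:gamma},
\begin{equation}\label{eq:gammaeq}
\gamma_s=i\bar\cA(\beta_-v^3-Y),\qquad\gamma_\sigma=i(\bar\cA Y_{ss}-\bar\cA'Y_s).
\end{equation}
Fix $\xi>0$, put $\kappa=\xi\tau$, and consider the times in $[t_0,T]$ at which $\kappa\geq3$. Choose a real $\psi_1\in C_c^\infty(-1,1)$ with integral $1$, and define
\[
\zeta=\frac{s+\kappa^2}\kappa,\qquad\psi=\kappa^{-1}\psi_1(\zeta),\qquad\Gamma(\sigma,\xi)=\int\gamma\,\psi\ud s .
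\]
On the window $|\zeta|\leq1$ we have $s\leq-6$ and $|s|\simeq\kappa^2$. The first equation in \eqref{eq:gammaeq} gives
\begin{equation}\label{eq:osc}
|\gamma-\Gamma|\lesssim\eta+\eps_1^3\kappa^{-1}\quad\text{for }|\zeta|\leq1 .
\end{equation}

We now differentiate $\Gamma$:
\[
\Gamma_\sigma=\int(\gamma_\sigma+2s\gamma_s)\psi\ud s+\int\gamma\,\bigl(\psi_\sigma+\partial_s(2s\psi)\bigr)\ud s .
\]
A computation gives $\psi_\sigma+\partial_s(2s\psi)=\kappa^{-1}\partial_\zeta(\zeta\psi_1)$. This function has mean zero and bounded $L^1_s$ norm, so the second integral is controlled by the right-hand side of \eqref{eq:osc}. In the first integral we insert \eqref{eq:gammaeq} and integrate by parts. Because $\cA''=s\cA$, the terms containing $s\bar\cA Y\psi$ cancel, and we are left with
\[
2i\beta_-\int s\bar\cA v^3\psi\ud s+i\int Y\,(3\bar\cA'\psi_s+\bar\cA\psi_{ss})\ud s .
\]
The last integral is $O(\kappa^{-1}\eta)$. Moreover, $v=\Re(\gamma\cA)$ and \eqref{eq:Airy} imply
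\[
s\bar\cA v^3=-\tfrac18\bigl(3|\gamma|^2\gamma+\gamma^3e^{2i\theta}+3|\gamma|^2\bar\gamma e^{-2i\theta}+\bar\gamma^3e^{-4i\theta}\bigr)+O(\eps_1^3\kappa^{-3}).
\]
We replace $\gamma$ by $\Gamma$ using \eqref{eq:osc}. Since $|\theta'|\simeq\kappa$ on the window, an integration by parts gives $\int e^{ij\theta}\psi\ud s=O(\kappa^{-2})$ for $j=\pm2,-4$. Altogether,
\begin{equation}\label{eq:Gamma}
\Gamma_\sigma=-\tfrac{3i}4\beta_-|\Gamma|^2\Gamma+O(\eta+\eps_1^3\kappa^{-1}).
\end{equation}

The main term does not change $|\Gamma|$, and $\int\kappa^{-1}\ud\sigma\leq\frac13$. At the first time under consideration we have $t=t_0$ or $\kappa=3$. In both cases $|\Gamma|\lesssim\mu$, by the definition of $\cK(t_0)$ or by \eqref{eq:step1}. Hence $|\Gamma|\lesssim\mu$ at all later times. Every point $s\leq-9$ is the center of a window, so \eqref{eq:osc} gives $|\gamma|\lesssim\mu$ there. This completes the bound for $\cK$.
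\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\it (i) implies (ii).} By \eqref{eq:local} and the Sobolev inequality, there is a constant $C(t_0)$ such that $\cK+\|y\|_{L^2}\leq C(t_0)\eps$ on $[t_0/2,t_0]$. For the same reason, \eqref{eq:decay} holds on $[1,t_0]$.

Suppose that $\cK\leq\eps_1$ on $[t_0/2,T]$, and let $\tau_0=(3t_0)^{1/3}$. For small $\eps_1$, Proposition~\ref{prop:energy} gives
\[
\eta\lesssim\tau_0^{-\frac12}(\tau/\tau_0)^{-\frac14}\bigl(C(t_0)\eps+\eps_1\bigr)\quad\text{on }[t_0,T].
\]
Proposition~\ref{prop:pointwise} then yields
\[
\cK\leq C_1\bigl(C(t_0)\eps+\tau_0^{-\frac12}\eps_1+\eps_1^3\bigr)\quad\text{on }[t_0/2,T],
\]
with $C_1\geq1$ independent of $t_0$. We fix $t_0$ so large that $C_1\tau_0^{-1/2}\leq\frac16$, and we set $\eps_1=6C_1C(t_0)\eps$. For small $\eps$ we obtain $\cK\leq\eps_1/2$.

The function $\cK$ is continuous, so $\cK\leq\eps_1$ as long as the solution exists. By \eqref{eq:pointwise} and \eqref{eq:H2}, the solution is global and satisfies \eqref{eq:decay}. Proposition~\ref{prop:energy} also gives \eqref{eq:ygrowth}.

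{\it (ii) implies (i).} Let $u^\delta$ be the solution with data $\delta u_0$. By \eqref{eq:H2} and the $L^2$ energy estimate, $\delta^{-1}u^\delta(t)\to e^{t\px\cH}u_0$ in $L^2$ as $\delta\to0$. Thus (ii) implies that $\|e^{t\px\cH}u_0\|_{L^\infty}\to0$ as $t\to\infty$ for every real $u_0\in\cS$, and hence for every complex $u_0\in\cS$.

Suppose that $\px\cH w=\lambda w$ with $0\neq w\in H^3$. As in Remark~\ref{rem:verify}, we have $w\in\cS$ and $\lambda\neq0$, so $\cH w\neq0$. If $\Re\lambda\geq0$, then the solution $e^{\lambda t}w$ does not decay. If $\Re\lambda<0$, then
\[
(e^{t\px\cH}u_0,\cH w)=e^{-\lambda t}(u_0,\cH w)
\]
is unbounded for $u_0=\cH\bar w$. Both cases are impossible.
\end{proof}

\section{Asymptotic Behavior}\label{sec:asymptotics}

The time $t_0$ is now fixed and $\eps_1\simeq\eps$. We put $\bar\eta=\eps t^{-1/6+C\eps}$. By \eqref{eq:ygrowth},
\[
\eta+\int_\sigma^\infty\eta\ud\sigma'\lesssim\bar\eta .
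\]
It suffices to consider $t\geq t_0$, since for $1\leq t\leq t_0$ the asserted error bounds follow from the size of the individual terms.

\begin{proof}[Proof of Corollary~\ref{cor:asymptotics}]
{\it Step 1: Convergence to a profile.} For $\sigma'>\sigma$, the difference $D=v(\sigma')-v(\sigma)$ is defined on $\cD_\tau$. By \eqref{eq:v} it solves $D''=(s+q)D+F$, where
\[
|q|\lesssim\eps^2\jap s^{-\frac12},\qquad\|F\|_{L^2}+\|D\|_{H^{-1}(\{1<|s|<2\})}\lesssim\bar\eta .
\]
Lemma~\ref{lem:ode} and \eqref{eq:gamma} show that $|D|\lesssim\bar\eta$ on $\cD_\tau$ and that $|D'|\lesssim\bar\eta$ on $\cD_\tau\cap[-16,16]$. Hence $v(\sigma)$ converges in $C^1_{\rm loc}(\R\setminus\{0\})$ to a solution $U$ of \eqref{eq:PII} with $\|U\|_*\lesssim\eps$. Moreover,
\begin{equation}\label{eq:vU}
\sup_{\cD_\tau}|v-U|\lesssim\bar\eta,\qquad|\tau u(t,\pm R)-U(0\pm)|+|\tau^2u_x(t,\pm R)-U'(0\pm)|\lesssim\bar\eta .
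\end{equation}
For $|x|\geq R$ the points $s=m(x)/\tau$ and $x/\tau$ lie on the same half-line, at distance $O(\tau^{-1})$. Therefore
\[
|U(s)-U(x/\tau)|\lesssim\eps\min\bigl(\tau^{-1}\jap s^{\frac14},\jap s^{-\frac14}\bigr)\lesssim\eps\tau^{-\frac12},
\]
and \eqref{eq:selfsim} follows.

\medskip
\noindent{\it Step 2: The interface conditions.} In the generic case $u(t,\pm R)=O(\eps\tau^{-2})$, which gives \eqref{eq:ifgen}. By Lemma~\ref{lem:ode}(b), $U$ then vanishes on $(0,\infty)$. Hence $u_x(t,R)=O(\tau^{-2}\bar\eta)$, and the first inequality in \eqref{eq:inside} improves to
\[
\|u-u(t,R)\varphi\|_{C^1(I)}\lesssim\tau^{-2}\bar\eta .
\]
Evaluating the derivative at $x=-R$ and using \eqref{eq:vU}, we obtain (b).

In the resonant case $u=u(t,R)\varphi+O(\eps\tau^{-2})$ on $I$. This gives (b) and the first condition in \eqref{eq:ifres}. Integrating $\Omega_x=\varphi(N-E)$ over $I$, we find
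\[
u_x(t,R)-\rho u_x(t,-R)=u(t,R)^2\int\alpha\varphi^3\ud x+O(\eps\tau^{-\frac52}).
\]
We multiply by $\tau^2$ and let $t\to\infty$ to get the second condition.

\medskip
\noindent{\it Step 3: The integral of $U$.} On intervals that do not contain the origin, any function $h$ satisfies
\begin{equation}\label{eq:integral}
\int h\ud s=\Bigl[\frac{h'}s+\frac h{s^2}\Bigr]+\int\Bigl(\frac{2h}{s^3}-\frac{h''-sh}s\Bigr)\ud s .
\end{equation}
Thus the improper integral of any solution to \eqref{eq:PII} with $\|U\|_*<\infty$ converges.

For $S\geq1$ let $\mathcal M(\sigma,S)$ be the integral of $u(t,\cdot)$ over $[-\tau S-m_-,\tau S-m_+]$. Since $u_t=E_x$, we have $\partial_\sigma\mathcal M=Y(\sigma,S)-Y(\sigma,-S)$. By Step 1, $\mathcal M(\sigma,S)\to\int_{-S}^SU$ as $\sigma\to\infty$. Because $\eta$ is integrable in $\sigma$, the function
\[
S\mapsto\int_{-S}^SU\ud s-\mathcal M(\log\tau_0,S)
\]
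belongs to $L^2(1,\infty)$. It has a limit as $S\to\infty$, which must therefore be zero. Hence $\int U=\int u(t_0,x)\ud x=M$.

\medskip
\noindent{\it Step 4: Uniqueness.} The function $\Theta$ from Remark~\ref{rem:profile} solves $\Theta''=s\Theta$ on both half-lines and satisfies the linearized interface conditions. This follows from $\Bi(0)=\sqrt3\Ai(0)$ and $\Bi'(0)=-\sqrt3\Ai'(0)$. It has integral $1$, since $\int_0^\infty\Ai=\frac13$, $\int_{-\infty}^0\Ai=\frac23$ and $\int_{-\infty}^0\Bi=0$.

Let $U_1,U_2$ solve \eqref{eq:PII} and the interface conditions, with $\|U_j\|_*\leq\nu$. Their difference $D$ solves $D''=(s+q)D$ with $|q|\lesssim\nu^2\jap s^{-1/2}$. Choose $d\in\R$ so that $h=D-d\Theta$ satisfies $h(0+)=0$ in the resonant case and $h'(0-)=0$ in the generic case. Note that $h''-sh=qD$, and that $h(0+)=0$ in both cases.

For $s>0$, Lemma~\ref{lem:ode}(b) gives first $|D|\lesssim|d|\jap s^{-3/4}$ and then $|h|+|h'|\lesssim\nu^2|d|$. The interface conditions imply $h(0-)=0$ and $|h'(0-)|\lesssim\nu|d|$. For $s<0$, Lemma~\ref{lem:ode}(c) gives $|D|\lesssim|d|\jap s^{-1/8}$. By \eqref{eq:gamma} we then have $|\gamma[h]'|\lesssim\nu^2|d|\jap s^{-7/8}$, and so $|\gamma[h]|\lesssim\nu|d|\jap s^{1/8}$. We apply \eqref{eq:integral} on $|s|\geq1$ and conclude that
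\[
\int U_1\ud s-\int U_2\ud s=d\,\bigl(1+O(\nu)\bigr).
\]
If $\nu$ is small and the two integrals agree, then $d=0$ and $D=0$. This finishes the proof of (a). The choice $U_1=U$, $U_2=0$ and $\nu\simeq\eps$ gives the expansion in Remark~\ref{rem:profile}.

\medskip
\noindent{\it Step 5: Modified scattering.} The error in \eqref{eq:Gamma} has integral $O(\bar\eta+\eps\kappa^{-1})$ over $[\sigma,\infty)$. Hence $|\Gamma|$ converges at this rate to a limit $b(\xi)\lesssim\eps$. It follows that the $\sigma$-derivative of $\Gamma\exp(\frac{3i}4\beta_-b^2\log\kappa)$ is integrable, with a tail of the same size. Thus there is $W_0(\xi)$ with $|W_0|=b$ and
\[
\Gamma=W_0(\xi)\exp\bigl(-\tfrac{3i}4\beta_-|W_0(\xi)|^2\log\kappa\bigr)+O(\bar\eta+\eps\kappa^{-1}).
\]

Given $x\leq-\tau$, let $\xi=\sqrt{|x|/(3t)}$, so that $\kappa^3=3t\xi^3$. For $\kappa\leq3$ the claim (c) follows from \eqref{eq:decay}. For $\kappa\geq3$, the point $s=m(x)/\tau=-\kappa^2+m_-/\tau$ lies in the window of $\xi$, and
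\[
\theta(s)=2t\xi^3-\tfrac\pi4-m_-\xi+O(\kappa^{-1}).
\]
We insert this, \eqref{eq:Airy} and \eqref{eq:osc} into $u=\tau^{-1}\Re(\gamma\cA)$. Since $\tau^{-1}\kappa^{-1/2}=(3t\xi)^{-1/2}$, we obtain (c) with $W(\xi)=e^{-im_-\xi}W_0(\xi)$.
\end{proof}

\end{document}
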